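\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\dRB}{\mathrm{dRB}}
\newcommand{\der}{\mathrm{der}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\MT}{MT}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}

\newtheorem{Thm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
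\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Examples}
\newtheorem{rk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Periods over fields of transcendence degree one, and the de Rham--Betti conjecture for abelian surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a form of the analytic subgroup theorem for periods in which the algebraic numbers are replaced by any field of transcendence degree one. If a cycle generates a semi-abelian variety over $\Qb$ with first Betti number $b$, its periods span a space of dimension at least $b/2$ over such a field. This bound is sharp. For $b=3$ it gives back Chudnovsky's theorems on $\pi/\omega$, $\eta/\omega$ and elliptic periods of the third kind. The case $b=4$ yields the de Rham--Betti conjecture for all powers of every abelian surface, which was open for surfaces without non-trivial endomorphisms. The proof is Gelfond's method, run on all the $N$-torsion points at once, with a trace in place of the usual norm.

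\medskip\noindent
\emph{Keywords:} periods, algebraic independence, de Rham--Betti classes, abelian surfaces.\\
\emph{MSC:} 11J85, 11J95, 14C15, 14K20.
\end{abstract}

\section{Introduction}
This paper has two main results. The one which concerns motives reads as follows.

\begin{Thm}\label{t1}
Let $A$ be an abelian surface over a number field $k\subset\C$, and let $r\ge1$. Every de Rham--Betti class in $H^j(A^r)(a)$ is the class of an algebraic cycle with rational coefficients if $j=2a$, and is zero otherwise. The de Rham--Betti group of $A_{\Qb}$ equals its Mumford--Tate group.
\end{Thm}

The argument can be outlined in a few lines. Galois descent reduces the statement to $\Qb$. Kreutz, Shen and Vial \cite{ksv} have treated the surfaces with $\End(A)\neq\Z$, so suppose that $\End(A)=\Z$. Wüstholz's analytic subgroup theorem leaves two candidates for the de Rham--Betti group: $\GSp_4$, and the image of $\GL_2$ in its symmetric cube. They have the same commutant on $H_1$, so that theorem does not tell them apart. The second group preserves a twisted cubic, which has a rational point. This produces a cycle $\lambda\in H_1(A,\Q)$ whose four periods define a point of $\P^3(\C)$ lying on a curve defined over $\Qb$. It remains to show that no such cycle exists.

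This is a special case of a general transcendence statement. Let $S$ be a semi-abelian variety over $\Qb$. We say that $\lambda\in H_1(S(\C),\Q)$ \emph{generates} $S$ if it does not come from a proper semi-abelian subvariety. When $S$ is simple, this just means that $\lambda\ne0$.

\begin{Thm}\label{t2}
Let $\omega_1,\dots,\omega_b$ be a basis of $H^1_{\dR}(S/\Qb)$, and suppose that $\lambda$ generates $S$. Let $F\supset\Qb$ be a subfield of $\C$ of transcendence degree $\le1$. Then
\[\dim_F\Big(F\int_\lambda\omega_1+\dots+F\int_\lambda\omega_b\Big)\ \ge\ \frac b2 .\]
\end{Thm}

In particular, as soon as $b\ge3$, two of the \emph{ratios} of the $b$ periods of $\lambda$ are algebraically independent. It follows that the ratios of the periods of a non-zero abelian variety have transcendence degree $\ge2$, unless it is isogenous to a power of a CM elliptic curve (Corollary \ref{c2}).

The idea of the proof is the following. In Gelfond's method one constructs small polynomials in a transcendental number $s$, and their smallness must beat the product of their degree and their logarithmic height. With one period, and zeros of order $T$ at the origin, the degree and the logarithmic height are both at least of order $T$, and the smallness falls short of $T^2$. We impose the zeros at all the points of order dividing $N$, where $N$ is a large power of $T$. The zeros in the direction of $\lambda$ become $N$ times denser, and the contribution of $T$ to the height becomes negligible. The polynomials now have coefficients in a field of very large degree, and taking their norm would destroy the gain. But the conjugates of a torsion point are torsion points, so \emph{all} the conjugate polynomials are small at $s$. We may therefore take a trace, which does not increase the degree in $s$.

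The starting point of this work was Kahn's paper \cite{descent} on Galois descent for motives, one purpose of which is to handle the ground field in the fullness conjectures of \cite{ff}. Once descent is available, the difficulty in the de Rham--Betti conjecture lies entirely over $\Qb$. That conjecture \cite[Ch.~7]{andre} was known for divisors on abelian varieties \cite{andre,bc}, for products of elliptic curves \cite{ksv,ff} and for powers of abelian surfaces with non-trivial endomorphisms \cite{ksv}. Ji has studied it for abelian varieties of type IV \cite{ji}. These results rest on Wüstholz's theorem \cite{wus} and, in places, on Chudnovsky's.

For $b=3$, Theorem \ref{t2} amounts to two theorems of Chudnovsky \cite[Ch.~7]{chud}: see Examples \ref{ex}. In higher dimension, work of Chudnovsky, Vasil'ev \cite{vas}, André \cite{andreG}, Grinspan \cite{gri} and Tosi \cite{tosi} produces two algebraically independent numbers in various sets of periods. Such a statement does not prevent the ratios from lying in a field of transcendence degree one, and this is what has to be excluded here. Other relatives of Theorem \ref{t2} are the results of Tubbs \cite{tubbs} on small transcendence degree, and those of Roy and Waldschmidt \cite{rw} on logarithms in fields of transcendence degree one. We borrow from Philippon and Waldschmidt \cite{pw} the extrapolation on derivatives along a period and the passage to an extremal quotient. Division points have long been used in transcendence proofs, for instance in \cite{masser}. What appears to be new is to combine all of them with a trace in Gelfond's method.

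We do not prove the de Rham--Betti conjecture for all abelian varieties. For products of elliptic curves and abelian surfaces we always determine the derived group, but the centre escapes us in one CM configuration (Theorem \ref{t3}). In dimension $3$, the subgroup $\SL_2\otimes\SO_3$ of $\Sp_6$ already leads to the case of equality in Theorem \ref{t2}, and we cannot rule it out in general.

\subsection*{Structure of the paper}
Part I proves Theorem \ref{t2}. Section \ref{s2} gathers what is needed on algebraic groups, and Section \ref{s3} what is needed on fields of transcendence degree one. The proof itself is in Section \ref{s4}; its key step is Lemma \ref{ltrace}. Part II contains the applications: to ratios of periods in \S\ref{s5}, to de Rham--Betti groups in \S\ref{s6}, and to cycles over number fields in \S\ref{s7}. The appendix proves a lemma from the geometry of numbers.

\subsection*{Terminology}
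We write $\Qb$ for the algebraic closure of $\Q$ in $\C$, and $h$ for the absolute logarithmic Weil height. The \emph{length} of a polynomial is the sum of the absolute values of its coefficients. The \emph{root discriminant} of a number field $K$ is $|d_K|^{1/[K:\Q]}$. The letter $c$ denotes a positive constant which depends only on the fixed data and may change from one occurrence to the next; numbered constants do not change.

\part{General theory}

\section{Universal vector extensions}\label{s2}

\subsection{The set-up}
Let $S$ be an extension of an abelian variety $S_{\rm ab}$ of dimension $g$ by a torus of dimension $t$, over $\Qb$. Put $b(S)=2g+t$. Let $G=S^\natural$ be the pull-back to $S$ of the universal vector extension of $S_{\rm ab}$. It is an extension of $S$ by $\G_a^g$, and its dimension is
\[n=b(S).\]
We use the following standard facts (\cite[\S10.1]{hodge3}, \cite{hw}). The space $\Lie G$ is dual to $H^1_{\dR}(S)$. The kernel of $\exp:\Lie G_\C\to G(\C)$ is $\Lambda=H_1(S(\C),\Z)$, and $\Lambda\otimes\C=\Lie G_\C$. The coordinates of $\lambda\in\Lambda$ in the basis dual to $(\omega_i)$ are the integrals $\int_\lambda\omega_i$. All this is functorial in $S$. The group $G[N]=N^{-1}\Lambda/\Lambda$ has $N^n$ elements and maps isomorphically onto $S[N]$.

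\begin{lemma}\label{lsub}
Let $B$ be a connected algebraic subgroup of $G_\C$, and let $S'$ be the quotient of $S$ by the image of $B$.\\
a) The image of $G[N]$ in $G_\C/B$ has $N^{b(S')}$ elements.\\
b) We have $\dim G_\C/B\le b(S')$. If equality holds, $\Lie B$ is the kernel of $\Lie G_\C\to\Lie S'^{\,\natural}_\C$.
\end{lemma}

\begin{proof}
The image $S_0$ of $B$ is a semi-abelian subvariety of $S_\C$, hence is defined over $\Qb$. The kernel of $B\to S_0$ is a vector group. So $B[N]\simeq S_0[N]$ has $N^{n-b(S')}$ elements, which gives a). For the same reason $H_1(B(\C),\Z)=H_1(S_0(\C),\Z)$. Therefore $\Lie B$ contains $H_1(S_0(\C),\C)$. This space has dimension $n-b(S')$ and is the kernel in question, whence b).
\end{proof}

\subsection{A projective embedding}
Choose a number field $k\subset\Qb$ over which $S$ is defined and its toric part is split.

\begin{prop}[Serre]\label{pserre}
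There is a projective variety $\bar G\subset\P^\kappa_k$, containing $G$ as a dense open subset, with the following properties.\\
a) The action of $G$ on itself by translations extends to $\bar G$.\\
b) There are entire functions $\Theta_0,\dots,\Theta_\kappa$ on $\Lie G_\C$, without common zero, such that $\exp z=(\Theta_0(z):\dots:\Theta_\kappa(z))$ and $|\Theta_l(z)|\le e^{c(1+|z|^2)}$.\\
c) We have $h(p)\le h(2p)+c$ for all $p\in G(\Qb)$.
\end{prop}

\begin{proof}
We take the compactification of \cite{serre}, for which a) and b) are established in \cite{serre,fw}. It is a bundle $\varpi:\bar G\to S_{\rm ab}$ with fibre $(\P^1)^{g+t}$. Its hyperplane class is $\varpi^*D+D_\infty$, where $D$ is symmetric and ample and $D_\infty$ is effective with support $\bar G-G$. Multiplication by $2$ extends to $\bar G$ and preserves each boundary component. Thus $[2]^*D_\infty-D_\infty$ is effective and supported on the boundary, while $[2]^*\varpi^*D\sim4\varpi^*D$. Heights attached to $\varpi^*D$ and to effective boundary divisors are bounded below on $G(\Qb)$. This proves c).
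\end{proof}

\begin{lemma}\label{ltors}
Let $N\ge2$ be a power of $2$ and let $p\in G[N]$. Then $h(p)\le c\log N$, and the degree and the root discriminant of $k(p)$ are at most $N^c$.
\end{lemma}

\begin{proof}
The first bound follows from Proposition \ref{pserre} c) by induction. The degree $d$ of $k(p)$ over $\Q$ is at most $[k:\Q]N^n$. Over the ring of integers of $k$ with finitely many primes inverted, $S$ extends to an extension of an abelian scheme by a torus. So $k(p)/\Q$ is unramified outside a finite set $\mathcal P$ of primes which depends neither on $N$ nor on $p$. At a place $w$ with ramification index $e$, the exponent of the different is at most $e-1+w(e)$ \cite[III, \S6]{corps}. Hence the root discriminant is at most $\prod_{\ell\in\mathcal P}(\ell d)$.
\end{proof}

\subsection{The zero estimate}
Here is the special case of \cite[Th.~2.1]{phil} that we need.

\begin{thm}[Philippon]\label{tphil}
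There is a constant $c_0$ with the following property. Let $W$ be a subspace of $\Lie G_\C$ and let $L,N,T\ge1$ be integers. Let $P$ be a complex form of degree $L$ on $\P^\kappa$ which does not vanish identically on $G$. Suppose that $P$ vanishes to order $>nT$ along $W$ at every point of $G[N]$. Then there is a connected algebraic subgroup $B\ne G_\C$ such that
\[T^{\dim W/(W\cap\Lie B)}\cdot\#\big((G[N]+B)/B\big)\le c_0\,L^{\dim G_\C/B}.\]
\end{thm}

\section{Fields of transcendence degree one}\label{s3}

\subsection{Degrees and lengths}\label{s3.1}
Suppose given finitely many complex numbers $y=(y_1,y_2,\dots)$ which generate a field of transcendence degree $\le1$. Choose a transcendental number $s$ such that they are algebraic over $k(s)$. Let $\theta$ be a primitive element of $k(s,y)/k(s)$ which is integral over $O_k[s]$, and put
\[R=O_k[s,\theta]\subset\C.\]
This ring is free of finite rank $\rho$ over $\Z[s]$. After multiplying all the $y_i$ by the same non-zero element of $\Z[s]$, we may and do assume that they lie in $R$.

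Fix a basis $e_1,\dots,e_\rho$ of $R$ over $\Z[s]$. For $\xi=\sum\xi_i(s)e_i\in R$, let $\deg\xi$ be the largest degree of the $\xi_i$, and let $\|\xi\|$ be the sum of their lengths. We have
\[\deg\xi\xi'\le\deg\xi+\deg\xi'+c,\qquad\|\xi\xi'\|\le c\|\xi\|\,\|\xi'\|.\]
This implies at once:

\begin{lemma}\label{lsize}
Let $\Psi\in O_k[Y]$ be a polynomial of degree $\le\delta$, with $\delta\ge1$, all of whose conjugates have length $\le e^\sigma$. Then $\Psi(y)\in R$ satisfies $\deg\Psi(y)\le c\delta$ and $\|\Psi(y)\|\le e^{\sigma+c\delta}$.\qed
\end{lemma}

\subsection{Gelfond's criterion}

\begin{prop}\label{pgel}
Let $(\delta_j)$ and $(\sigma_j)$ be increasing sequences of positive numbers tending to infinity, with $\delta_j\le\sigma_j$ and with $\delta_{j+1}/\delta_j$, $\sigma_{j+1}/\sigma_j$ bounded. There is no sequence of non-zero elements $\xi_j\in R$ such that
\[\deg\xi_j\le\delta_j,\qquad\log\|\xi_j\|\le\sigma_j,\qquad\frac{\log|\xi_j|}{\delta_j\sigma_j}\longrightarrow-\infty.\]
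\end{prop}

\begin{proof}
For the ring $\Z[s]$ this is Gelfond's criterion, in the form given by Brownawell \cite{brown}. In general, consider the matrix of multiplication by $\xi_j$ in the basis $(e_i)$. Its determinant $Q_j\in\Z[s]$ is non-zero, of degree $\le c\delta_j$ and of length $\le e^{c\sigma_j}$. As a complex matrix, it has the eigenvalue $\xi_j$, and all its eigenvalues have modulus $\le e^{c\sigma_j}$. So $|Q_j|\le|\xi_j|e^{c\sigma_j}$, and the first case applies to $(Q_j)$.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

\subsection{An extremal quotient}
Suppose that the theorem fails. Then there is an $F$-subspace $W\subset\Lie S^\natural\otimes_{\Qb}F$ with $\lambda\in W_\C$ and $\dim W<b(S)/2$. For a non-zero quotient $S'$ of $S$, let $W'$ be the image of $W$ in $\Lie S'^{\,\natural}\otimes F$. The image of $\lambda$ is non-zero, since $\lambda$ generates $S$. The ratio $\dim W'/b(S')$ takes finitely many values. Replace $(S,W,\lambda)$ by a quotient for which it is minimal, and $\lambda$ by a multiple. With the notation of \S\ref{s2} and $m=\dim W$, we then have
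\begin{equation}\label{eq1}
0\ne\lambda\in\Lambda\cap W_\C,\qquad1\le m<\frac n2,\qquad\frac{\dim W'}{b(S')}\ge\frac mn\ \text{ for every non-zero quotient }S'.
\end{equation}

Write $Z_0,\dots,Z_\kappa$ for the coordinates of $\P^\kappa$. Let $\partial_1,\dots,\partial_n$ be a basis of $\Lie G$ over $k$. By Proposition \ref{pserre} a), these vector fields are regular on $\bar G$. On the affine variety $\bar G\cap\{Z_i\ne0\}$, with coordinates $x_l=Z_l/Z_i$, each $\partial_jx_l$ is therefore given by a polynomial in the $x$'s. After multiplying the $\partial_j$ by an integer, we may take these polynomials with coefficients in $O_k$.

Choose a basis $D_a=\sum_jy_{aj}\partial_j$ ($1\le a\le m$) of $W$, with the $y_{aj}$ in a ring $R$ as in \S\ref{s3.1}. Number it so that
\[\lambda=\lambda_1D_1+\dots+\lambda_mD_m,\qquad\lambda_a\in\C,\quad\lambda_m\ne0.\]

For $q\in G(\C)$, let $i(q)$ be the least index $i$ such that $Z_i(q)\ne0$. It is the same for algebraic points which are conjugate over $k$. For a form $P$ of degree $L$ and $\mu=(\mu_1,\dots,\mu_m)$, put
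\[|q|=\max_l\big|(Z_l/Z_{i(q)})(q)\big|\ge1,\qquad D^\mu P(q)=\big(D_1^{\mu_1}\cdots D_m^{\mu_m}(P/Z_{i(q)}^L)\big)(q).\]

\subsection{The parameters}
Fix an integer $C>c_0$. Let $X$ run through the powers of $2$. It is assumed large throughout, and no constant depends on it. Put
\[T=X^n,\qquad T_1=nCT,\qquad N=X^{n^2},\qquad L=NX^m,\qquad U=LX^{2(n-m)}.\]
Then
\begin{equation}\label{eq2}
L^n=N^nT^m,\qquad U\ge XTL,\qquad T^2\le L.
\end{equation}
The first inequality comes from $2m\le n-1$. This is where the hypothesis $m<n/2$ matters.

\begin{lemma}\label{lzero}
Let $P$ be a form of degree $L$ which does not vanish identically on $G$. Then $D^\mu P(q)\ne0$ for some $q\in G[N]$ and some $\mu$ with $|\mu|\le T_1$.
\end{lemma}

\begin{proof}
Otherwise Theorem \ref{tphil}, applied with $CT$, gives a subgroup $B$. Let $S'$ be as in Lemma \ref{lsub}, and put $b'=b(S')$, $n'=\dim G_\C/B$ and $m'=\dim W_\C/(W_\C\cap\Lie B)$. Then $1\le n'\le b'$ and
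\[(CT)^{m'}N^{b'}\le c_0N^{n'}X^{mn'}.\]
If $n'<b'$, we get $N\le c_0X^{n^2/2}$, which is false for large $X$. If $n'=b'$, then $m'=\dim W'$ by Lemma \ref{lsub} b). By \eqref{eq1} we have $m'\ge mn'/n>0$, so that $X^{mn'}\le T^{m'}$. This gives $C\le C^{m'}\le c_0$, a contradiction.
\end{proof}

\subsection{Traces}
Let $\Sigma$ be a set of representatives of the orbits of $\Gal(\Qb/k)$ on $G[N]$. For $p\in\Sigma$, $\beta\in k(p)$ and a complex form $P$ of degree $L$, put
\[\ell_{p,\beta,\mu}(P)=\sum_\sigma\sigma(\beta)\,D^\mu P(\sigma p),\]
where $\sigma$ runs through the $k$-embeddings of $k(p)$ into $\C$. This is linear in $P$. If $\beta$ runs through a basis of $k(p)/k$, the matrix $(\sigma\beta)$ is invertible. So
\begin{equation}\label{eq3}
\ell_{p,\beta,\mu}(P)=0\text{ for all $\beta$ in the basis}\iff D^\mu P(\sigma p)=0\text{ for all }\sigma.
\end{equation}

\begin{lemma}\label{ltrace}
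There are a constant $c_1$ and, for each $p\in\Sigma$, a basis $\mathcal B_p$ of $k(p)/k$, such that the following hold for all $\beta\in\mathcal B_p$.\\
a) $|\sigma\beta|\cdot|\sigma p|^{2L}\le e^{c_1L\log X}$ for every $k$-embedding $\sigma$.\\
b) If $M$ is a monomial of degree $L$ and $|\mu|\le3T_1$, then $\ell_{p,\beta,\mu}(M)\in R$, and
\[\deg\ell_{p,\beta,\mu}(M)\le c_1T,\qquad\|\ell_{p,\beta,\mu}(M)\|\le e^{c_1L\log X}.\]
\end{lemma}

\begin{proof}
Let $x(p)$ be the coordinates of $p$ in the chart $Z_{i(p)}\ne0$. Apply Lemma \ref{lA} to $k(p)$ and $x(p)$ with $J=2L$, and extract a $k$-basis $\mathcal B_p$ from the resulting $\Q$-basis. By Lemma \ref{ltors}, for $\beta\in\mathcal B_p$ and for every embedding $\tau:k(p)\to\C$ we have
\begin{equation}\label{eq4}
|\tau\beta|\max_l|\tau x_l(p)|^{2L}\le e^{cL\log X}.
\end{equation}
This contains a). Moreover, the product of $\beta$ with any monomial of degree $\le2L$ in $x(p)$ is an algebraic integer.

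For b), replace the $y_{aj}$ by indeterminates $Y_{aj}$ and differentiate the monomial $M/Z_{i(p)}^L$ formally. This gives a polynomial $\Phi\in O_k[x,Y]$ such that $D^\mu M(\sigma p)=\Phi(\sigma x(p),y)$ for all $\sigma$. Its degree is $\le|\mu|$ in $Y$, and $\le L+c|\mu|\le2L$ in $x$. Each derivation multiplies the length by at most $cL$. So the conjugates of $\Phi$ have length at most $(cL)^{3T_1}\le e^{cT\log X}$.

Thus $\beta\,\Phi(x(p),Y)$ has integral coefficients, and by \eqref{eq4} its conjugates have length $\le e^{cL\log X}$. Since $[k(p):k]\le N^n$, the same is true of
\[\Psi(Y)=\Tr_{k(p)/k}\big(\beta\,\Phi(x(p),Y)\big)\in O_k[Y].\]
The degree of $\Psi$ is at most $3T_1$, and $\Psi(y)=\ell_{p,\beta,\mu}(M)$. We conclude by Lemma \ref{lsize}.
\end{proof}

\subsection{The auxiliary polynomial}
For $0<\varepsilon<1$, put $T_0=\lfloor\varepsilon T\rfloor$ and
\[\mathcal I=\{\mu\mid\mu_1+\dots+\mu_{m-1}\le2T_1,\ \mu_m<T_0\}.\]
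The elements of $\mathcal I$ satisfy $|\mu|\le3T_1$.

\begin{lemma}\label{laux}
One can choose $\varepsilon$, independently of $X$, so that there is a form $P=\sum_Ma_MM$ of degree $L$ with the following properties.\\
a) The $a_M$ are elements of $\Z[s]$ of degree $<T$ and of length $\le e^{cL\log X}$.\\
b) $P$ does not vanish identically on $G$.\\
c) $D^\mu P(q)=0$ for all $q\in G[N]$ and $\mu\in\mathcal I$.
\end{lemma}

\begin{proof}
We use only the monomials in $n+1$ of the $Z_l$ which are algebraically independent on the affine cone over $\bar G$. There are at least $L^n/n!$ of them in degree $L$. Since $s$ is transcendental, b) holds unless all the integer coefficients of the $a_M$ vanish. These coefficients are our unknowns. By \eqref{eq2}, there are at least $N^nT^{m+1}/n!$ of them.

By \eqref{eq3}, condition c) says that $\ell_{p,\beta,\mu}(P)=0$ for $p\in\Sigma$, $\beta\in\mathcal B_p$ and $\mu\in\mathcal I$. There are exactly $N^n$ pairs $(p,\beta)$. By Lemma \ref{ltrace} b), each of these conditions is equivalent to at most $\rho(c_1+2)T$ linear equations, with integer coefficients of absolute value $\le e^{c_1L\log X}$. The total number of equations is at most
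\[N^n\cdot(2T_1+1)^{m-1}\varepsilon T\cdot\rho(c_1+2)T\le c_2\,\varepsilon\,N^nT^{m+1},\]
where $c_2$ does not depend on $\varepsilon$. Choose $\varepsilon\le1/(2c_2\,n!)$. There are then at least twice as many unknowns as equations, and Siegel's lemma gives a non-zero solution satisfying a).
\end{proof}

We fix this $\varepsilon$ and this $P$.

\subsection{Extrapolation}

\begin{lemma}\label{lext}
There is a constant $c_3>0$ such that
\[|D^\mu P(q)|\le|q|^{2L}e^{-c_3U}\qquad\text{for all }q\in G[N]\text{ and }|\mu|\le T_1.\]
\end{lemma}

\begin{proof}
Let $f=P(\Theta_0,\dots,\Theta_\kappa)$. We view the $D_a$, and $D_\lambda=\sum\lambda_aD_a$, as constant vector fields on $\Lie G_\C$. By Proposition \ref{pserre} b), Lemma \ref{laux} a) and Cauchy's inequalities,
\begin{equation}\label{eq5}
\log|D^\mu f(z)|\le cL(\log X+|z|^2)\qquad(|\mu|\le T_1).
\end{equation}
The set $\mathcal I$ is stable under decreasing any component of $\mu$. So Lemma \ref{laux} c) and the Leibniz rule show that $D^\mu f$ vanishes on $N^{-1}\Lambda$ for all $\mu\in\mathcal I$.

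Let $\mathcal K$ be a closed fundamental parallelotope of $\Lambda$ in $\Lambda\otimes\R$. It is compact, and $q=\exp z$ for some $z\in\mathcal K\cap N^{-1}\Lambda$. Let $\mu'$ be a multi-index with $\mu'_m=0$ and $|\mu'|\le T_1$, and consider the entire function
\[\varphi(w)=D^{\mu'}f(z+w\lambda)\qquad(w\in\C).\]
For $j<T_0$, the operator $D_\lambda^jD^{\mu'}$ is a linear combination of operators $D^\mu$ with $\mu\in\mathcal I$. As $\lambda\in\Lambda$, it follows that $\varphi$ vanishes to order $\ge T_0$ at every point of $N^{-1}\Z$. By \eqref{eq5}, we have $\log|\varphi(w)|\le c_4L(\log X+|w|^2)$ for a constant $c_4$.

Let $r\ge1$ be an integer. Divide $\varphi$ by $\prod_{|u|\le Nr}(w-u/N)^{T_0}$, where $u\in\Z$, and apply the maximum principle on the disc of radius $5r$. We have $|w-u/N|\le2r$ if $|w|\le1$, and $|w-u/N|\ge4r$ if $|w|=5r$. Hence, for $|w|\le1$,
\[\log|\varphi(w)|\le c_4L(\log X+25r^2)-2NrT_0\log2\le c_4L(\log X+25r^2)-\frac\varepsilon2\,rLX^{n-m}.\]
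Here we used $NT_0\ge\varepsilon NT/2=\varepsilon LX^{n-m}/2$. Take $r=\lfloor\varepsilon X^{n-m}/(100c_4)\rfloor$. The right-hand side is then at most
\[c_4L\log X-\frac\varepsilon4\,rLX^{n-m}\le-cU,\]
because $L\log X=o(U)$. For the same reason, factors of size $e^{cL\log X}$ are harmless in what follows.

By Cauchy's inequalities for $\varphi$, we obtain $|D_\lambda^jD^{\mu'}f(z)|\le e^{-cU}$ for $j\le T_1$. Now $D_m=\lambda_m^{-1}(D_\lambda-\sum_{a<m}\lambda_aD_a)$. So $D^\mu$, for $|\mu|\le T_1$, is a linear combination of these operators with coefficients of total size $\le e^{cT}$. Therefore
\begin{equation}\label{eq6}
|D^\mu f(z)|\le e^{-cU}\qquad(|\mu|\le T_1).
\end{equation}

Finally, let $i=i(q)$, so that $D^\mu P(q)=D^\mu(f\Theta_i^{-L})(z)$. The function $\max_l|\Theta_l|$ is bounded below on $\mathcal K$, so $|\Theta_i(z)|\ge1/(c|q|)$. The first derivatives of $\Theta_i$ are bounded near $\mathcal K$. So a lower bound of the same form holds on a ball of radius $1/(c|q|)$ around $z$. Cauchy's inequalities give
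\[|D^{\mu}(\Theta_i^{-L})(z)|\le|\mu|!\,(c|q|)^{L+|\mu|}\le|q|^{2L}e^{cL\log X}\qquad(|\mu|\le T_1).\]
The lemma follows from this, \eqref{eq6} and the Leibniz rule.
\end{proof}

\subsection{End of the proof}
By Lemmas \ref{lzero} and \ref{laux} b) and by \eqref{eq3}, there are $p\in\Sigma$, $\beta\in\mathcal B_p$ and $|\mu|\le T_1$ such that
\[\xi=\ell_{p,\beta,\mu}(P)=\sum_Ma_M\,\ell_{p,\beta,\mu}(M)\]
is not zero. By Lemmas \ref{ltrace} b) and \ref{laux} a), $\xi$ belongs to $R$ and
\[\deg\xi\le cT,\qquad\log\|\xi\|\le cL\log X.\]
Lemma \ref{lext} applies to every conjugate $\sigma p$, since these are points of $G[N]$. With Lemma \ref{ltrace} a), it gives
\[|\xi|\le\sum_\sigma|\sigma\beta|\,|\sigma p|^{2L}e^{-c_3U}\le N^ne^{c_1L\log X-c_3U}\le e^{-c_3U/2}.\]

We have such an element for $X=2^j$ and every large $j$. By \eqref{eq2},
\[\frac U{T\cdot L\log X}\ge\frac X{\log X}\longrightarrow\infty.\]
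Since $T$ and $L$ are fixed powers of $X$, this contradicts Proposition \ref{pgel}. Theorem \ref{t2} is proved.\qed

\part{Applications}

\section{Ratios of periods}\label{s5}

\begin{cor}\label{c1}
Suppose that $\lambda$ generates $S$ and that $b(S)\ge3$. Then the point $\big(\int_\lambda\omega_1:\dots:\int_\lambda\omega_b\big)$ of $\P^{b-1}(\C)$ lies on no curve defined over $\Qb$.
\end{cor}

\begin{proof}
Otherwise the ratios of its coordinates generate over $\Qb$ a field $F$ of transcendence degree $\le1$. The periods span a line over $F$, and $1<b/2$.
\end{proof}

\begin{cor}\label{c2}
Let $A$ be a non-zero abelian variety over $\Qb$ which is not isogenous to a power of a CM elliptic curve. Then two of the ratios of the non-zero entries of a period matrix of $H^1(A)$ are algebraically independent.
\end{cor}

\begin{proof}
There are three cases. If $A$ has a simple factor $S$ of dimension $\ge2$, take any $\lambda\ne0$ on $S$. If it has two non-isogenous elliptic factors $E$ and $E'$, take $S=E\times E'$ and a cycle with both components non-zero. If it has an elliptic factor $E$ without complex multiplication, take $S=E^2$ and a cycle whose components form a basis of $H_1(E(\C),\Q)$. In each case $\lambda$ generates $S$, and its periods are $\Qb$-linear combinations of those of $A$. Apply Corollary \ref{c1}.
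\end{proof}

\begin{ex}\label{ex}
Let $E$ be an elliptic curve with algebraic Weierstrass invariants. Let $\omega$ be a non-zero period and $\eta$ the corresponding quasi-period.\\
a) For $S=E\times\G_m$, Corollary \ref{c1} says that $\eta/\omega$ and $\pi/\omega$ are algebraically independent. Let $\exp_Eu$ be an algebraic point of infinite order. For the corresponding extension of $E$ by $\G_m$, it says the same of $\eta/\omega$ and $\zeta(u)-u\eta/\omega$. These are the theorems of Chudnovsky mentioned in the introduction.\\
b) Suppose that $E$ has no complex multiplication, and let $(\omega,\tau\omega)$ be a basis of its periods. By Corollary \ref{c2} and the Legendre relation, two of the numbers $\tau$, $\eta/\omega$, $\pi/\omega^2$ are algebraically independent.\\
c) If $E'$ is a second such curve, not isogenous to $E$, then two of the numbers $\eta/\omega$, $\eta'/\omega'$, $\omega'/\omega$ are algebraically independent.
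\end{ex}

\begin{rk}
The bound of Theorem \ref{t2} is attained by every simple CM abelian surface. Indeed, in an eigenbasis of $H^1_{\dR}$, the periods of $\lambda$ are algebraic multiples of $p_1,p_2,\pi/p_1,\pi/p_2$. They span a space of dimension $\le2$ over $\Qb(p_1/p_2)$.
\end{rk}

\section{De Rham--Betti groups}\label{s6}

\subsection{The set-up}
A \emph{de Rham--Betti structure} consists of a finite-dimensional $\Q$-vector space $V$, a $\Qb$-vector space $V_{\dR}$ and an isomorphism $\gamma:V\otimes\C\simeq V_{\dR}\otimes\C$. These structures form a Tannakian category, neutralised by $V$. Let $A\ne0$ be an abelian variety over $\Qb$, and take $V=H_1(A(\C),\Q)$ and $V_{\dR}=\Lie A^\natural$. The Tannakian group of this object is the \emph{de Rham--Betti group} $G_{\dRB}(A)\subset\GL(V)$.

Let $\sL(A)$ be the Lefschetz group, that is, the centraliser of $\End(A)$ in the group of similitudes of a polarisation. Write $\nu$ for its multiplier character. Hodge classes on the powers of $A$ are absolute Hodge \cite{deligne}, hence are de Rham--Betti classes. So
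\begin{equation}\label{eq7}
G_{\dRB}(A)\subset\MT(A)\subset\sL(A).
\end{equation}

We recall the known facts that we shall use.

\begin{prop}\label{pknown}
a) The group $G_{\dRB}(A)$ is connected and reductive.\\
b) Its commutant in $\End(V)$ is $\End(A)\otimes\Q$.\\
c) The character $\nu$ is non-trivial on it.
\end{prop}

\begin{proof}
Connectedness is proved in \cite[\S2]{ksv}. Reductivity and b) are consequences of Wüstholz's theorem. They follow from \cite[Th.~1]{ksv}, applied to $A$ and to $A\times A$; see also \cite{andre,bc}. Statement c) expresses the transcendence of $\pi$.
\end{proof}

\subsection{The twisted cubic}

\begin{prop}\label{pcubic}
Let $A$ be an abelian surface over $\Qb$ with $\End(A)=\Z$. Then $G_{\dRB}(A)^{\der}=\Sp(V)$.
\end{prop}

\begin{proof}
Put $\sH=G_{\dRB}(A)$. By Proposition \ref{pknown}, $V$ is an absolutely irreducible representation of $\sH$, hence of $\sH^{\der}$. It is symplectic of dimension $4$, so $\sH^{\der}$ has rank $\le2$. The irreducible representation of dimension $4$ of $\SL_2\times\SL_2$ which is faithful on the Lie algebra is orthogonal. So either $\sH^{\der}=\Sp(V)$, or $\sH^{\der}_{\Qb}$ is $\SL_2$ acting by the symmetric cube.

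Suppose that we are in the second case. Then $\sH$ has a unique closed orbit $Y$ in the space $\P(V)$ of lines of $V$. It is a twisted cubic, and it is defined over $\Q$ by uniqueness. The line bundle $\mathcal O_Y(1)\otimes\Omega^1_Y$ has degree $1$. So $Y$ has a rational point by the Riemann--Roch theorem. Let $\lambda\in V$ be a vector representing it.

The comparison isomorphism $\gamma$ is a complex point of the torsor of $\otimes$-isomorphisms between the Betti and de Rham fibre functors. This is an $\sH$-torsor defined over $\Qb$, so it has a $\Qb$-point $\gamma_0$. Thus $\gamma=\gamma_0\circ u$ with $u\in\sH(\C)$. As $u$ preserves $Y$, the point $[\gamma(\lambda)]$ lies on the curve $\gamma_0(Y)\subset\P(V_{\dR})$, which is defined over $\Qb$. But $A$ is simple, so $\lambda$ generates $A$. This contradicts Corollary \ref{c1}.
\end{proof}

\subsection{Main result}
Consider the following condition on $A$:
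\begin{equation}\tag{$*$}\label{star}
\begin{gathered}
\text{two simple CM factors of $A$ whose CM fields have}\\
\text{the same Galois closure are isogenous.}
\end{gathered}
\end{equation}
It is obviously satisfied by powers of a simple abelian variety and by products of elliptic curves. When the simple factors have dimension $\le2$, it can only fail for quartic CM fields which are not Galois over $\Q$.

\begin{thm}\label{t3}
Let $A$ be an abelian variety over $\Qb$ whose simple factors have dimension $\le2$.\\
a) The three groups in \eqref{eq7} have the same derived group.\\
b) They are equal if $A$ satisfies \eqref{star}.
\end{thm}

\begin{proof}
We may assume that $A$ is a product of pairwise non-isogenous simple varieties $A_i$. Put $\sH=G_{\dRB}(A)$ and $\sL=\sL(A)$. The algebra $\End(A_i)\otimes\Q$ is $\Q$, a real quadratic field, an indefinite quaternion algebra over $\Q$, or a CM field $K_i$ of degree $2\dim A_i$ \cite[\S2]{mz}. In the last case, $K_i$ is not biquadratic.

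Over $\Qb$, let $U_1,\dots,U_e$ be the distinct irreducible $\sL$-modules which occur in the homology of the non-CM factors. Each $U_j$ carries a symplectic form with multiplier $\nu$. It has dimension $2$, except when it is the homology of a surface with endomorphism ring $\Z$. The kernel of $\nu$ in $\sL_{\Qb}$ is the product of $\prod_j\Sp(U_j)$ and of the norm one tori of the fields $K_i$. In particular, $\sL$ is connected and $\sL^{\der}_{\Qb}=\prod_j\Sp(U_j)$. By Proposition \ref{pknown}, the $U_j$ remain irreducible and pairwise non-isomorphic under $\sH$.

a) The group $\sH^{\der}_{\Qb}$ maps onto each $\Sp(U_j)$. This follows from irreducibility if $\dim U_j=2$, and from Proposition \ref{pcubic} if $\dim U_j=4$. So each $j$ determines a simple ideal of $\Lie\sH^{\der}_{\Qb}$, which maps isomorphically onto $\mathfrak{sp}(U_j)$, while the other simple ideals act trivially on $U_j$. It suffices to show that these ideals are distinct.

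Suppose that $j\ne j'$ give the same ideal. Then $U_j$ and $U_{j'}$ have the same dimension, and are isomorphic under $\sH^{\der}$. Indeed, $\mathfrak{sp}_2$ and $\mathfrak{sp}_4$ have only one irreducible representation of dimension $2$ and $4$ respectively. The connected centre of $\sH$ acts on $U_j$ and $U_{j'}$ by characters whose squares both equal $\nu$. These characters are therefore equal. So $U_j\simeq U_{j'}$ under $\sH$, a contradiction.

b) By a), it is enough to prove that the restriction map on geometric characters
\[X^*(\sL)\otimes\Q\longrightarrow X^*(\sH)\otimes\Q\]
is injective. This map commutes with $\Gal(\Qb/\Q)$. For a CM factor $A_i$ and $\sigma\in\Hom(K_i,\Qb)$, let $\chi_\sigma$ be the character of $\sL$ on the corresponding eigenline. Let $M_i$ be the span of the $\chi_\sigma-\chi_{\bar\sigma}$. Then
\[X^*(\sL)\otimes\Q=\Q\nu\oplus\bigoplus_iM_i,\]
and $M_i$ is the part of $\Q[\Hom(K_i,\Qb)]$ on which complex conjugation acts by $-1$.

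The Galois group of the Galois closure of $K_i$ is cyclic of order $2$, cyclic of order $4$, or dihedral of order $8$. In each case $M_i$ is a faithful irreducible $\Q$-representation of it. By \eqref{star}, the summands above are therefore simple and pairwise non-isomorphic. So the kernel of the restriction map is a sum of some of them. It does not contain $\nu$, by Proposition \ref{pknown} c). Nor does it contain any $M_i$: otherwise $\chi_\sigma=\chi_{\bar\sigma}$ on the connected group $\sH$, and the commutant of $\sH$ on $H_1(A_i)$ would be larger than $K_i$. Hence the kernel is zero.
\end{proof}

\section{Descent to number fields}\label{s7}

Let $k\subset\C$ be a number field and let $Z$ be a smooth projective $k$-variety. A \emph{de Rham--Betti class} in $H^j(Z)(a)$ is an element of $H^j_{\dR}(Z/k)$ whose image in $H^j(Z(\C),\C)$ lies in $H^j(Z(\C),(2\pi i)^a\Q)$. The following statement, together with Theorem \ref{t3} b), contains Theorem \ref{t1}.

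\begin{thm}\label{t4}
Let $A$ be an abelian variety over $k$. Suppose that the simple factors of $A_{\Qb}$ have dimension $\le2$ and that $A_{\Qb}$ satisfies \eqref{star}. Let $\alpha$ be a de Rham--Betti class in $H^j(A^r)(a)$. If $j\ne2a$, then $\alpha=0$. If $j=2a$, then $\alpha$ is the class of an algebraic cycle with rational coefficients defined over $k$. Over $\Qb$, it is a polynomial in divisor classes.
\end{thm}

\begin{proof}
The class $\alpha$ is fixed by $G_{\dRB}(A_{\Qb})$, which equals $\sL(A_{\Qb})$ by Theorem \ref{t3} b). This group contains the homotheties, so $\alpha=0$ unless $j=2a$. By \cite[\S\S3--4]{milne}, its invariants in $\bigoplus_aH^{2a}(A^r(\C),\Q(a))$ are generated by divisor classes. So $\alpha$ is the class of a cycle $z$ with rational coefficients, defined over a finite Galois extension $l/k$.

We descend $z$ by a transfer, as in \cite{descent}. The de Rham cycle class is Galois equivariant, and $\alpha$ is defined over $k$. So $\alpha$ is also the class of
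\[\frac1{[l:k]}\sum_{g\in\Gal(l/k)}g(z),\]
which is defined over $k$.
\end{proof}

\begin{cor}
For $A$ as in Theorem \ref{t4}, the de Rham--Betti realisation is fully faithful on the rigid pseudo-abelian $\otimes$-category of homological motives over $k$ generated by $A$.
\end{cor}

\begin{proof}
Every object of this category is a direct summand of a sum of Tate twists of motives of powers of $A$. By duality, morphisms between their realisations are given by de Rham--Betti classes on powers of $A$.
\end{proof}

In particular, the de Rham--Betti conjecture holds for all powers of any curve of genus $2$ over a number field.

\appendix
\section{Small multipliers}

The purpose of this lemma is to clear the denominators of a point at the same cost at every archimedean place, and to do so with enough elements to detect non-vanishing by traces.

\begin{lemma}\label{lA}
Let $K$ be a number field of degree $d$ and root discriminant $\Delta$. Let $x=(x_0,\dots,x_\kappa)\in K^{\kappa+1}$ have one coordinate equal to $1$, and let $J\ge1$ be an integer. Then $K$ has a $\Q$-basis consisting of elements $\beta$ with the following properties.\\
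a) The product of $\beta$ with any monomial of degree $\le J$ in $x$ is an algebraic integer.\\
b) For every embedding $\tau:K\to\C$,
\[|\tau\beta|\max_l|\tau x_l|^J\le\sqrt d\;\Delta\;e^{Jh(x)}.\]
\end{lemma}

\begin{proof}
Let $\mathfrak a$ be the fractional ideal generated by the $x_l$, and put $H_\tau=\max_l|\tau x_l|$. By the definition of the height,
\[e^{dh(x)}=N(\mathfrak a)^{-1}\prod_\tau H_\tau.\]
All the elements of $\mathfrak a^{-J}$ satisfy a). View $\mathfrak a^{-J}$ as a lattice in $K\otimes\R$, with the Euclidean norm given by $\sum_\tau H_\tau^{2J}|\tau\beta|^2$. The trace form identifies the dual lattice with $\mathfrak a^J\mathfrak d^{-1}$, where $\mathfrak d$ is the different. The dual norm is given by $\sum_\tau H_\tau^{-2J}|\tau\beta'|^2$.

Let $\beta'$ be a non-zero element of $\mathfrak a^J\mathfrak d^{-1}$. By the inequality of arithmetic and geometric means,
\[\sum_\tau H_\tau^{-2J}|\tau\beta'|^2\ge d\Big(N(\mathfrak a)^J|d_K|^{-1}\prod_\tau H_\tau^{-J}\Big)^{2/d}=d\,\big(\Delta e^{Jh(x)}\big)^{-2}.\]
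Banaszczyk's transference theorem \cite[Th.~2.1]{ban} states that the last successive minimum of a Euclidean lattice of rank $d$, multiplied by the first minimum of its dual, is at most $d$. So $\mathfrak a^{-J}$ contains $d$ linearly independent elements of norm at most $\sqrt d\,\Delta e^{Jh(x)}$. They satisfy b).
\end{proof}

\end{document}
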